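\documentclass[english]{article}
\usepackage{amsmath,amsthm,amssymb,babel}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}{Lemma}
\def\eq#1{(\ref{#1})}
\def\phi{\varphi}
\def\RR{{\mathbb R}}
\def\NN{{\mathcal N}}

\title{\sc Weyl's law for non-homogeneous eigenvalue problems involving a potential, and Friedlander's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\noindent{\small{\sc Abstract}. We prove Weyl's law for the Ljusternik--Schnirelmann values of a non-homogeneous eigenvalue problem with an indefinite potential. The problem is set in an Orlicz-Sobolev space over an arbitrary bounded open set. The case of the $p$-Laplacian settles Friedlander's conjecture for the eigenvalues defined by the Krasnoselskii genus. For the cohomological index we obtain a remainder estimate for the $p$-Laplacian, of the classical order up to a squared logarithm, and Weyl's law for the $p(x)$-Laplacian. We deduce, for every $p>1$ and without unique continuation, Courant's nodal bound up to a lower order term, and Pleijel's theorem in all sufficiently high dimensions.}

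\section{Introduction and preliminary results}
Let $\Omega\subset\RR^N$, $N\geq2$, be a nonempty bounded open set, and let $\phi(t)=a(|t|)t$ be an odd increasing homeomorphism of $\RR$. We consider the problem
\begin{equation}\label{1}
\left\{\begin{array}{ll}
-{\rm div}(a(|\nabla u|)\nabla u)+V(x)|u|^{m(x)-2}u=\lambda(|u|^{q-2}+\theta|u|^{s(x)-2})u &\mbox{in }\Omega,\\
u=0 &\mbox{on }\partial\Omega,
\end{array}\right.
\end{equation}
where $q>1$, $\theta\in\{0,1\}$ and $m,s:\overline\Omega\to(1,\infty)$ are continuous. Mih\u ailescu, R\u adulescu and Repov\v s \cite{MRR} showed that, under a suitable balance of the growth rates, every number above the infimum of the Rayleigh quotient is an eigenvalue of such a problem. That infimum is the first term of a sequence of minimax values. Our aim is to find the asymptotic behavior of the whole sequence.

This question has been open even for the homogeneous model
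\begin{equation}\label{2}
-\Delta_pu+V(x)|u|^{p-2}u=\lambda|u|^{p-2}u\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }\partial\Omega,
\end{equation}
with $V=0$ and the usual eigenvalues $\lambda_k$, defined by the Krasnoselskii genus. Garc\'{\i}a Azorero and Peral \cite{GP} and Friedlander \cite{F} proved that $\lambda_k$ has order $k^{p/N}$, and Friedlander conjectured a Weyl law. Mazurowski \cite{Ma} proved such a law with the genus replaced by the cohomological index, and Bobkov \cite{B} did so with the cogenus. Both proofs rest on the superadditivity of the counting function over disjoint domains. This property is not known for the genus, and the original conjecture is recorded as open in \cite{B}. For \eq{1} the usual proof of superadditivity fails for every index, because the Rayleigh quotient may blow up at the origin. For the $p(x)$-Laplacian, Perera and Squassina \cite{PS} obtained upper and lower bounds whose exponents differ unless $p$ is constant.

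A related question concerns nodal domains. Dr\'abek and Robinson \cite{DR} proved that a $k$-th eigenfunction of the $p$-Laplacian has at most $2k-2$ of them for $k\geq2$, and that unique continuation would give Courant's bound $k$. Unique continuation was recently established in the plane \cite{Me}, but it is not available for $N\geq3$. Pleijel's theorem \cite{P} improves Courant's bound for large $k$ by a factor smaller than one. It was extended in \cite{B} to $p$ near $2$, and to $p$ near $1$ when $N=2,3$.

We now describe the functional setting. Put $\Phi(t)=\int_0^t\phi$, and write $h^-$ and $h^+$ for the minimum and maximum of a function $h$. We assume that
\begin{equation}\label{3}
1<\phi_0\leq\frac{t\phi(t)}{\Phi(t)}\leq\phi^0<\infty\quad\mbox{and}\quad t^q+t^\sigma\leq C_0\Phi(t)\qquad\mbox{for all }t>0,
\end{equation}
\begin{equation}\label{4}
q\leq m^-\leq m^+\leq\sigma,\qquad q<s^-\leq s^+\leq\sigma\ \mbox{ if }\theta=1,
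\end{equation}
\begin{equation}\label{5}
V\in L^r(\Omega)\ \mbox{ for some }r>\max\{1,N/m^-\}.
\end{equation}
By \eq{3},
\begin{equation}\label{6}
\Phi(\tau t)\leq\tau\Phi(t)\ \ (0\leq\tau\leq1),\qquad \Phi(\tau t)\leq\tau^{\phi^0}\Phi(t)\ \ (\tau\geq1),
\end{equation}
and $t^\beta\leq C_0\Phi(t)$ for $q\leq\beta\leq\sigma$. For an open set $U$, the Orlicz-Sobolev space $W^1L_\Phi(U)$ consists of the functions $u$ for which $\Phi(|u|)+\Phi(|\nabla u|)$ is integrable. It is reflexive, and norm convergence in it is equivalent to modular convergence. The closure of $C_0^\infty(U)$ is denoted by $W_0^1L_\Phi(U)$, and its elements are extended by zero.

For a continuous exponent $p(x)>1$ we write $|\cdot|_{p(x)}$ for the Luxemburg norm of $L^{p(x)}(\Omega)$. The integral $\int_\Omega|u|^{p(x)}dx$ lies between $|u|_{p(x)}^{p^-}$ and $|u|_{p(x)}^{p^+}$ (see \cite{KR}).
\smallskip

\noindent{\bf Remark 1.} Two cases of \eq{3}--\eq{5} should be kept in mind.

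1) Problem \eq{2} corresponds to $\Phi(t)=t^p/p$, $q=m=\sigma=p$ and $\theta=0$.

2) The problem of \cite{MRR} corresponds to $\Phi=\Phi_1+\Phi_2$, $q=q_2$, $s=q_1$, $\theta=1$ and $\sigma=(\phi_1)_0$, in the notation of that paper. Its hypotheses imply ours when $q_2$ is constant and $q_2<q_1^-$.
\smallskip

Next we recall the two indices that will be used. Let $K$ be a compact symmetric subset of a Banach space, with $0\notin K$. Its {\it genus} $\gamma(K)$ is the least $k$ for which there is an odd continuous map $K\to\RR^k\setminus\{0\}$. Its {\it cohomological index} $i_c(K)$ is the least $k$ for which the $k$-th power of the Stiefel--Whitney class of the covering $K\to K/\{\pm1\}$ vanishes in \v Cech cohomology modulo $2$ \cite{FR}. One has $i_c\leq\gamma$.

The letter $i$ stands for either index. The index of an arbitrary symmetric set that omits $0$ is defined as the supremum of the indices of its compact symmetric subsets. The standard monotonicity, continuity and subadditivity properties \cite{FR,PAO,R} give the following rules.
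\begin{enumerate}
\item[(I1)] If there is an odd continuous map $A\to B$, then $i(A)\leq i(B)$. Moreover, $i(\RR^k\setminus\{0\})=k$.
\item[(I2)] If $A$ is a finite union of relatively open symmetric sets $A_j$, then $i(A)\leq\sum_ji(A_j)$.
\item[(I3)] If $Y$ is a closed subspace of codimension at most $k$, then $i(A)\leq i(A\cap Y)+k$.
\end{enumerate}

Our proof of Weyl's law uses only these rules, and never superadditivity. We start from the subadditivity of the Neumann problem on cubes, observed by Friedlander \cite{F}. Lower bounds come from subtracting the complement of a set in a large cube. This reverses the packing argument used by Liokumovich, Marques and Neves \cite{LMN} and in \cite{Ma}. The main new tool is Lemma \ref{l3}. It passes from Neumann to Dirichlet conditions, without homogeneity, at a cost only logarithmically larger than the area of the boundary.

\section{The main results}
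On $X=W_0^1L_\Phi(\Omega)$ define
$$J_V(u)=\int_\Omega\Big(\Phi(|\nabla u|)+\frac{V(x)}{m(x)}|u|^{m(x)}\Big)dx,\qquad
I(u)=\int_\Omega\Big(\frac{|u|^q}{q}+\theta\frac{|u|^{s(x)}}{s(x)}\Big)dx.$$
An {\it eigenfunction} of \eq{1} is a nonzero critical point of $J_V-\lambda I$. For $k\geq1$ set
$$A_k(V)=\inf_{i(K)\geq k}\ \max_{u\in K}\frac{J_V(u)}{I(u)},$$
where $K$ runs over the compact symmetric subsets of $X\setminus\{0\}$. Thus $A_1(V)$ is the number $A(V)$ of \cite{MRR}. The counting function is
$$\NN(\lambda)=\#\{k;\ A_k(V)<\lambda\}=i(\{u\in X;\ J_V(u)<\lambda I(u)\}).$$

\begin{teo}\label{t1}
Assume \eq{3}, \eq{4} and \eq{5}, and let $i=\gamma$ or $i=i_c$. There is a constant $w\in(0,\infty)$, depending only on $N$, $\Phi$, $q$ and $i$, such that
$$\lim_{\lambda\to\infty}\frac{\NN(\lambda)}{\lambda^{N/q}}=w|\Omega|,\qquad\mbox{that is,}\qquad
A_k(V)\sim\Big(\frac{k}{w|\Omega|}\Big)^{q/N}\ \mbox{ as }k\to\infty.$$
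The convergence is uniform for $V$ in bounded subsets of $L^r(\Omega)$.

If moreover $\sigma>m^+$, and $\sigma>s^+$ when $\theta=1$, then for every $\lambda$ problem \eq{1} has at least $\NN(\lambda)$ pairs $\pm u$ of eigenfunctions.
\end{teo}

In the first case of Remark 1, with $i=\gamma$ and $V=0$, this is Friedlander's conjecture. In the second case it shows that a large $\lambda$ carries at least $(w+o(1))|\Omega|\lambda^{N/q}$ pairs of eigenfunctions.

For problem \eq{2} we write $\lambda_k$ instead of $A_k(V)$, and $w_p$ instead of $w$. To our knowledge, the next result is the first remainder estimate for $p\neq2$ and $N\geq2$.

\begin{teo}\label{t2}
Let $1<p<\infty$ and $i=i_c$. If $\Omega$ is a Lipschitz domain and $V\in L^\infty(\Omega)$, then for problem \eq{2}
$$\NN(\lambda)=w_p|\Omega|\lambda^{N/p}+O\big(\lambda^{(N-1)/p}(\log\lambda)^2\big)\qquad\mbox{as }\lambda\to\infty.$$
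\end{teo}

For $p=2$, Courant's classical estimate \cite{C} has one logarithm instead of two, and the power of $\lambda$ cannot be lowered.

Now let $\nu_k$ be the supremum of the number of nodal domains, taken over all eigenfunctions of \eq{2} whose eigenvalue is at most $\lambda_k$.

\begin{teo}\label{t3}
Let $1<p<\infty$, $V\in L^\infty(\Omega)$, and $i=\gamma$ or $i=i_c$.

\noindent a) If $\Omega$ is a Lipschitz domain, then $\nu_k\leq k+O\big(k^{1-1/N}(\log k)^2\big)$.

\noindent b) If $p\leq2$, then
$$\limsup_{k\to\infty}\frac{\nu_k}{k}\leq\Big(\frac4N\Big)^N\Gamma\Big(1+\frac N2\Big)^2,$$
and the right-hand side is smaller than $1$ for $N\geq12$.

\noindent c) If $p>2$, there is $C_p$, depending only on $p$, such that for $N\geq C_p$
$$\limsup_{k\to\infty}\frac{\nu_k}{k}\leq C_pN^{-2/p}.$$
\end{teo}

Thus, for every $p>1$ and all large $N$, Courant's bound holds with strict inequality for all but finitely many $k$.

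Finally, we turn to the eigenvalues of the $p(x)$-Laplacian defined by the quotient of Luxemburg norms, as in \cite{FL,PS}. Their counting function is
$${\mathcal M}(\lambda)=i_c\big(\{u\in W_0^{1,p(x)}(\Omega);\ |\nabla u|_{p(x)}<\lambda|u|_{p(x)}\}\big).$$

\begin{teo}\label{t4}
Let $i=i_c$. The function $p\mapsto w_p$ is continuous on $(1,\infty)$. If $\Omega$ is a Lipschitz domain and $p:\overline\Omega\to(1,\infty)$ is H\"older continuous, then
$$\lim_{\lambda\to\infty}\frac{{\mathcal M}(\lambda)}{\lambda^N}=\int_\Omega w_{p(x)}\,dx.$$
\end{teo}

Several questions remain open. We do not compute $w$, and we do not know whether it is the same for the two indices. Theorem \ref{t1} requires the exponent $q$ to be constant. We do not prove Pleijel's theorem in low dimensions for general $p$.

\section{Proof of Theorem \ref{t1}}
All cubes are open and have sides parallel to the axes. For a bounded open set $U$ put
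$$F_U(u)=\int_U\Big(\Phi(|\nabla u|)-\frac{|u|^q}{q}\Big)dx,$$
and define
\begin{align*}
d(U)&=i(\{u\in W_0^1L_\Phi(U);\ F_U(u)<0\}),\\
n(U)&=i(\{u\in W^1L_\Phi(U);\ F_U(u)<0\}).
\end{align*}
For a cube of side $\ell$ we write $d(\ell)$ and $n(\ell)$. Clearly $d\leq n$, and $d$ is monotone under inclusion.

Let $\mu>0$ and $L=\mu^{1/q}$. The substitution $u(x)=L^{-1}v(Lx)$ preserves the gradient. It shows that
\begin{equation}\label{7}
d(LU)=i\Big(\Big\{u\in W_0^1L_\Phi(U);\ \int_U\Phi(|\nabla u|)\,dx<\frac\mu q\int_U|u|^q\,dx\Big\}\Big),
\end{equation}
and likewise for $n$. In particular, $d(LU)$ and $n(LU)$ are nondecreasing in $L$.

If $F$ is negative on a set which is split into finitely many pieces, then it is negative on one of them. By (I1) and (I2), therefore,
\begin{equation}\label{8}
n(U)\leq\sum_jn(U_j)
\end{equation}
whenever finitely many disjoint open sets $U_j\subset U$ cover $U$ up to a null set.

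We first establish some auxiliary results.

\begin{lemma}\label{l1}
There is $c=c(N)\geq1$ with the following property. Let $Q$ be a cube of side $\delta$, and let $u\in W^1L_\Phi(Q)$ either have mean zero or vanish on at least half of $Q$. Then
$$\int_Q\Phi\Big(\frac{|u|}{c\delta}\Big)dx\leq\int_Q\Phi(|\nabla u|)\,dx.$$
\end{lemma}
\begin{proof}
By \cite[Lemma 7.16]{GT}, $|u(x)|\leq\int_QG(x,y)|\nabla u(y)|\,dy$ almost everywhere, where $G(x,y)=C_N|x-y|^{1-N}$. The integral of $G$ over $Q$ in either variable is at most $c\delta$. It remains to apply Jensen's inequality and Fubini's theorem.
\end{proof}

Put $C_1=1+2C_0$, and fix $\delta_0\in(0,1)$ such that $2C_1c\delta_0\leq1$ and $e^{\sqrt N\delta_0}\leq2$. If $\delta\leq\delta_0$ and $u$ is as in Lemma \ref{l1}, then \eq{6} and \eq{3} give
\begin{equation}\label{9}
C_1\int_Q\Phi(|u|)\,dx\leq\frac12\int_Q\Phi(|\nabla u|)\,dx,\qquad\mbox{and hence}\quad F_Q(u)\geq0.
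\end{equation}
So the mean value does not vanish on $\{F_Q<0\}$, and $n(\delta)\leq1$ for $\delta\leq\delta_0$.

\begin{lemma}\label{l2}
The limit $w=\lim_{\ell\to\infty}n(\ell)/\ell^N$ exists, equals $\inf_{\ell>0}n(\ell)/\ell^N$, and belongs to $(0,\infty)$.
\end{lemma}
\begin{proof}
Monotonicity and \eq{8} give $n(\ell')\leq\lceil\ell'/\ell\rceil^Nn(\ell)$ for all $\ell,\ell'>0$. Hence the limit exists and equals the infimum, which is at most $\delta_0^{-N}$.

To see that $w>0$, use the scaling above to find a cube $Q$, of side $\ell_0$, and $\psi\in C_0^\infty(Q)$ with $F_Q(\psi)=-\alpha<0$. Let $\beta=\max_{|t|\leq1}F_Q(t\psi)\geq0$. A cube of side $j\ell_0$ contains $M=j^N$ translates $\psi_1,\dots,\psi_M$ of $\psi$ with disjoint supports.

Let $k$ be the integer part of $\alpha M/(2\alpha+2\beta)$. Let $S$ be the $k$-skeleton of $[-1,1]^M$, that is, the set of points with at most $k$ coordinates in $(-1,1)$. For $t\in S$,
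$$F\Big(\sum_lt_l\psi_l\Big)\leq k\beta-(M-k)\alpha<0.$$
The complex $S$ is $(k-1)$-connected, so there is an odd continuous map $S^k\to S$. Thus $n(j\ell_0)\geq k+1$, and $w\geq\alpha\ell_0^{-N}/(2\alpha+2\beta)$.
\end{proof}

\begin{lemma}\label{l3}
Let $U$ be a union of $M$ disjoint cubes of side $\ell\geq2$. Then
$$n(U)\leq d\big((1+1/\ell)U\big)+CM\ell^{N-1}\log\ell,$$
where $C$ depends only on $N$ and on upper bounds for $C_0$ and $\phi^0$.
\end{lemma}
\begin{proof}
Let $\rho(x)={\rm dist}(x,\partial U)$, and define $T$ by $e^T=C_1\ell(c\ell)^{\phi^0}$. Divide each cube of $U$ into equal small cubes of side in $[\delta_0/2,\delta_0]$, and {\it mark} those which meet $\{\rho<T\}$. Let $Y\subset W^1L_\Phi(U)$ consist of the functions with mean zero on each marked cube and on each of the $M$ large cubes. Its codimension is at most $CM\ell^{N-1}\log\ell$.

Put $g=e^{-\rho}$ and $\mu=1+1/\ell$. For $u\in Y$ with $F_U(u)<0$, set $v=(1-g)u$. The factor $1-g$ is Lipschitz and vanishes on $\partial U$, so $v\in W_0^1L_\Phi(U)$. Since $|\nabla g|\leq g$, convexity gives
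$$\Phi(|\nabla v|)\leq(1-g)\Phi(|\nabla u|)+g\Phi(|u|),\qquad
\frac\mu q|v|^q\geq\frac\mu q|u|^q-2g|u|^q.$$
Using $|u|^q\leq C_0\Phi(|u|)$, we obtain
\begin{equation}\label{10}
\int_U\Big(\Phi(|\nabla v|)-\frac\mu q|v|^q\Big)dx\leq F_U(u)-\frac1{q\ell}\int_U|u|^qdx+\int_Ug\big(C_1\Phi(|u|)-\Phi(|\nabla u|)\big)dx.
\end{equation}

On a small cube $g$ varies by a factor of at most $2$. By \eq{9}, each marked cube therefore makes a nonpositive contribution to the last integral. On the other cubes $g\leq e^{-T}$. By Lemma \ref{l1} on the large cubes, \eq{6} and $F_U(u)<0$, their total contribution is at most
$$C_1e^{-T}\int_U\Phi(|u|)\,dx\leq C_1e^{-T}(c\ell)^{\phi^0}\int_U\Phi(|\nabla u|)\,dx\leq\frac1{q\ell}\int_U|u|^qdx.$$
So the left-hand side of \eq{10} is negative.

The map $u\mapsto v$ is linear and continuous. By (I1), (I3) and \eq{7}, we get $n(U)\leq d(\mu^{1/q}U)+{\rm codim}\,Y$. Since $\mu^{1/q}\leq\mu$, the lemma follows.
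\end{proof}

\begin{lemma}\label{l4}
We have $\lim_{L\to\infty}d(L\Omega)/L^N=w|\Omega|$.
\end{lemma}
\begin{proof}
Take a grid of cubes of side $\delta$. Let $U$ be the union of the $M$ cubes of the grid that are contained in $\Omega$. Since $\Omega$ is open, $|\Omega\setminus U|\to0$ as $\delta\to0$. We keep $\delta$ fixed and small, and let $L\to\infty$.

For the lower bound, enclose $U$ in a cube made of $k^N$ cubes of the grid. By \eq{8},
$$n(LU)\geq n(kL\delta)-(k^N-M)\,n(L\delta)=w|U|L^N+o(L^N).$$
Lemma \ref{l3}, with $\ell=L\delta$, gives $n(LU)\leq d((L+1/\delta)\Omega)+o(L^N)$. Hence
$$\liminf_{L\to\infty}d(L\Omega)/L^N\geq w|U|.$$

For the upper bound, dilate the grid by $L$. Divide its cubes outside $LU$ into small cubes of side in $[\delta_0/2,\delta_0]$. Suppose that $L\Omega$ covers at most half of a small cube $Q$. Then \eq{9} gives $F_Q(u)\geq0$ for every $u\in W_0^1L_\Phi(L\Omega)$. The other small cubes number at most $CL^N|\Omega\setminus U|$, and each of them has $n(Q)\leq1$. By (I1) and (I2),
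$$d(L\Omega)\leq Mn(L\delta)+CL^N|\Omega\setminus U|=\big(w|U|+C|\Omega\setminus U|+o(1)\big)L^N.$$
Letting $\delta\to0$ completes the proof.
\end{proof}

The potential and the second nonlinearity are removed by the following lemma.

\begin{lemma}\label{l5}
Let $\epsilon\in(0,1)$ and $\|V\|_{L^r}\leq R$. There is $\lambda_0$, independent of $V$, such that for each $\lambda\geq\lambda_0$ some closed subspace $Y\subset X$ of codimension at most $\epsilon\lambda^{N/q}$ satisfies
$$\int_\Omega\big(|V||u|^{m(x)}+\lambda\theta|u|^{s(x)}\big)dx\leq\epsilon\int_\Omega\Phi(|\nabla u|)\,dx\qquad\mbox{for all }u\in Y.$$
\end{lemma}
\begin{proof}
Take a grid of side $\delta=\kappa\lambda^{-1/q}$. Let $Y$ consist of the functions with mean zero on every cube $Q$ of the grid. If $\kappa$ is a large constant and $\lambda$ is large, then at most $\epsilon\lambda^{N/q}$ cubes meet $\Omega$. This bounds the codimension.

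Let $u\in Y$ and $\beta\in\{m^-,m^+\}$. By \eq{5}, $W^{1,\beta}(Q)$ embeds in $L^{\beta r'}(Q)$. The H\"older and Sobolev--Poincar\'e inequalities then give
$$\int_Q|V||u|^\beta dx\leq CR\,\delta^{\beta-N/r}\int_Q|\nabla u|^\beta dx\leq CR\,\delta^{\beta-N/r}\int_Q\Phi(|\nabla u|)\,dx.$$
If $\theta=1$ and $\beta\in\{s^-,s^+\}$, Poincar\'e's inequality gives
$$\lambda\int_Q|u|^\beta dx\leq C\kappa^\beta\lambda^{1-\beta/q}\int_Q\Phi(|\nabla u|)\,dx.$$
In both cases the coefficient tends to zero as $\lambda\to\infty$. We sum over $Q$ and use $t^{h(x)}\leq t^{h^-}+t^{h^+}$ for $h=m,s$.
\end{proof}

We can now prove the theorem. On the subspace $Y$ of Lemma \ref{l5},
$$(1-\epsilon)\int_\Omega\Phi(|\nabla u|)\,dx\leq J_V(u)-\lambda I(u)+\frac\lambda q\int_\Omega|u|^qdx\leq(1+\epsilon)\int_\Omega\Phi(|\nabla u|)\,dx.$$
Put $L_\pm=(\lambda/(1\pm\epsilon))^{1/q}$. By (I3) and \eq{7},
$$d(L_+\Omega)-\epsilon\lambda^{N/q}\leq\NN(\lambda)\leq d(L_-\Omega)+\epsilon\lambda^{N/q}.$$
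We apply Lemma \ref{l4} and let $\epsilon\to0$. This proves the asymptotic formula and its uniformity in $V$.

For the last assertion, consider the even $C^1$ functional $J_V-\lambda I$. Since $X\subset W_0^{1,\sigma}(\Omega)$, its lower order terms have compact derivatives. Under the additional hypothesis they are bounded by $C+C(\int_\Omega\Phi(|\nabla u|)\,dx)^\tau$ for some $\tau<1$. So the functional is coercive and bounded from below.

Let $(u_j)$ be a Palais--Smale sequence. Along a subsequence it converges weakly to some $u$, and
$$\int_\Omega a(|\nabla u_j|)\nabla u_j\cdot\nabla(u_j-u)\,dx\to0.$$
By strict monotonicity, the gradients converge almost everywhere along a further subsequence. By convexity, $\int_\Omega\Phi(|\nabla u_j|)\,dx\to\int_\Omega\Phi(|\nabla u|)\,dx$. Together with \eq{6}, these two facts give $u_j\to u$ in $X$.

The functional vanishes at $0$, and it is negative on a compact symmetric set of genus at least $\NN(\lambda)$. Clark's theorem \cite{Cl,R} then gives at least $\NN(\lambda)$ pairs of nonzero critical points. The proof of Theorem \ref{t1} is complete. \hfill$\Box$

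\section{Proof of Theorem \ref{t2}}
From now on $\Phi(t)=t^p/p$ and $q=p$. We write $d_p$ and $n_p$ when the exponent has to be displayed. In this section $i=i_c$.

We need the known behavior of this index under joins, which is also the basis of \cite{Ma}. We include a short proof.

\begin{lemma}\label{l6}
For $j=1,\dots,l$, let $E_j$ be a Banach space and $A_j\subset E_j\setminus\{0\}$ an open symmetric cone. Let $A$ be the set of nonzero $(u_1,\dots,u_l)$ with $u_j\in A_j\cup\{0\}$ for all $j$. Then $i_c(A)\geq\sum_ji_c(A_j)$.
\end{lemma}
\begin{proof}
We may discard the empty $A_j$. Let $1\leq k_j\leq i_c(A_j)$ be integers. An odd partition of unity maps any compact symmetric subset of $A_j$ into a finite symmetric polyhedron contained in $A_j$. So there are such polyhedra $P_j$ with $i_c(P_j)\geq k_j$, and their join maps oddly into $A$.

Let $P$ be a finite complex with a free involution $T$. By the transfer exact sequence, $i_c(P)\geq k$ if and only if there are chains $c_0,\dots,c_{k-1}$ modulo $2$ such that $c_h$ has degree $h$, $c_0$ has an odd number of vertices, and $\partial c_h=(1+T)c_{h-1}$. Such a sequence is the same as an equivariant, augmentation preserving chain map from the standard cell complex of $S^{k-1}$ to that of $P$.

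The augmented chain complex of a join is the shifted tensor product of those of its factors. Taking the tensor product of the maps for the $P_j$, we obtain such a chain map from $S^{k_1-1}*\dots*S^{k_l-1}=S^{k_1+\dots+k_l-1}$ to $P_1*\dots*P_l$. It transports the required sequence of chains from this sphere to the join.
\end{proof}

By homogeneity the sets $\{F_U<0\}$ are cones, so $d$ is superadditive over disjoint open sets. In particular, $k^Nd(\ell)\leq d(k\ell)\leq n(k\ell)$ for every integer $k\geq1$. With Lemma \ref{l2} this gives
$$d(\ell)\leq w_p\ell^N\leq n(\ell).$$
Lemma \ref{l3} gives $n(\ell)\leq d(\ell+1)+C\ell^{N-1}\log\ell$ for $\ell\geq2$. Combining these inequalities, we find
\begin{equation}\label{11}
|d(\ell)-w_p\ell^N|+|n(\ell)-w_p\ell^N|\leq C\ell^{N-1}\log(1+\ell)\qquad\mbox{for all }\ell\geq1.
\end{equation}
The constant is uniform for $p$ in compact subsets of $(1,\infty)$.

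Let $L\geq2$. Consider the maximal dyadic cubes of side at least $1$ that are contained in $L\Omega$. Such a cube of side $2^j$ lies within distance $C2^j$ of $\partial(L\Omega)$. Since $\Omega$ is Lipschitz, there are at most $C(L/2^j)^{N-1}$ of them, and $0\leq j\leq C\log L$. The rest of $L\Omega$ is covered, up to a null set, by at most $CL^{N-1}$ further unit cubes of the grid.

We bound $d(L\Omega)$ from below by superadditivity over the maximal cubes, and from above by (I2) over all these cubes. By \eq{11},
$$\big|d(L\Omega)-w_p|\Omega|L^N\big|\leq CL^{N-1}\sum_{0\leq j\leq C\log L}(1+j)\leq CL^{N-1}(\log L)^2.$$

Finally, by \eq{7}, $\NN(\lambda)$ lies between the values of $d(L\Omega)$ at $L=(\lambda\pm\|V\|_\infty)^{1/p}$. Both values of $L$ equal $\lambda^{1/p}+O(1)$. The proof of Theorem \ref{t2} is complete. \hfill$\Box$

\section{Proof of Theorem \ref{t3}}
For a bounded open set $D$, let $\mu_1(D)$ be the first Dirichlet eigenvalue of $-\Delta_p$ in $D$. We write $\|\cdot\|_p$ for the $L^p$ norm and $\omega_N$ for the volume of the unit ball.

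Let $u$ be an eigenfunction of \eq{2} with eigenvalue $\lambda\leq\lambda_k$, and let $D_1,\dots,D_\nu$ be distinct nodal domains of $u$. The function $u$ is continuous, and its restriction $u_j$ to $D_j$ belongs to $W_0^{1,p}(D_j)$ by \cite[Lemma 5.6]{CFG}. Testing the equation with $u_j$ gives
\begin{equation}\label{12}
J_V(u_j)=\lambda I(u_j),\qquad\mbox{and hence}\qquad\mu_1(D_j)\leq\lambda_k+\|V\|_\infty.
\end{equation}

a) The inequality $i_c\leq\gamma$ shows that $\lambda_k$ is largest for $i=i_c$. So it suffices to treat this index.

By \eq{12}, $J_V=\lambda I$ on the span of $u_1,\dots,u_\nu$, whence $\nu\leq\NN(\lambda_k+1)$. On the other hand, $\NN(\lambda_k)<k$. Theorem \ref{t2} now gives
$$\nu\leq k+\NN(\lambda_k+1)-\NN(\lambda_k)\leq k+O\big(\lambda_k^{(N-1)/p}(\log\lambda_k)^2\big).$$
Since $\lambda_k=O(k^{p/N})$, assertion a) follows.
\smallskip

b) We use a substitution of Lindqvist \cite{L}. For $p\leq2$, the odd map $f\mapsto v=|f|^{2/p-1}f$ is continuous from $W_0^{1,2}$ to $W_0^{1,p}$. By H\"older's inequality,
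$$\frac{\|\nabla v\|_p}{\|v\|_p}\leq\frac2p\,\frac{\|\nabla f\|_2}{\|f\|_2}.$$
Therefore $d_p(\ell)\geq d_2(p\ell/2)$. The classical Weyl law then gives $w_p\geq\omega_N(p/4\pi)^N$.

In the unit ball, the identity $N\int|v|^p=-p\int|v|^{p-2}v\,x\cdot\nabla v$ shows that $\mu_1\geq(N/p)^p$. By the Faber--Krahn inequality and \eq{12},
$$|D_j|\geq\omega_N(N/p)^N(\lambda_k+\|V\|_\infty)^{-N/p}.$$
We sum over $j$ and use $k\sim w_p|\Omega|\lambda_k^{N/p}$, to obtain
$$\limsup_{k\to\infty}\frac{\nu_k}k\leq\frac1{\omega_N^2}\Big(\frac{4\pi}N\Big)^N=\Big(\frac4N\Big)^N\Gamma\Big(1+\frac N2\Big)^2=:\kappa_N.$$
Finally, $\kappa_{12}=720^2/3^{12}<1$, $\kappa_{13}<0.8$, and $\kappa_{N+2}/\kappa_N=4(1+2/N)^{-N}<1$ for $N\geq3$.
\smallskip

c) Here we do not use the Faber--Krahn inequality. We show instead that each nodal domain carries many functions whose Rayleigh quotient is nearly minimal. The test functions are those of Payne, P\'olya and Weinberger \cite{PPW}; see \cite{FHT} for eigenvalue ratios of the $p$-Laplacian. Their directions are chosen as in Milman's proof of Dvoretzky's theorem \cite{MS}.

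\begin{lemma}\label{l7}
Let $p>2$. There are $c,C>0$, depending only on $p$, with the following property. If $N\geq C$ and $D\subset\RR^N$ is a nonempty bounded open set, then $W_0^{1,p}(D)$ has a subspace of dimension at least $cN^{2/p}$ on which
$$\|\nabla v\|_p^p\leq(1+C/N)\,\mu_1(D)\,\|v\|_p^p.$$
\end{lemma}
\begin{proof}
After a dilation, $\mu_1(D)=1$. Let $f\geq0$ be a first eigenfunction with $\|f\|_p=\|\nabla f\|_p=1$. Consider the seminorm $[e]=\|e\cdot\nabla f\|_p$ on $\RR^N$.

{\it Step 1. There is a subspace $H\subset\RR^N$ of dimension at least $cN^{2/p}$ on which $[e]\leq CN^{-1/2}|e|$.}

Choose an orthonormal basis $e_1,\dots,e_N$ so that each $e_j$ maximizes $[e]$ among the unit vectors orthogonal to its predecessors. Then $[e_j]$ is nonincreasing. Since $p>2$, we also have $\sum_j[e_j]^p\leq\|\nabla f\|_p^p=1$. Let $H_0$ be the span of the $e_j$ with $j>N/2$, and let $l\geq N/2$ be its dimension. On $H_0$ the seminorm is Lipschitz with constant $b=(2/N)^{1/p}$.

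By Fubini's theorem, the mean of $[e]^p$ over the unit sphere of $H_0$ is at most the mean of $|e\cdot e_N|^p$, which is at most $Cl^{-p/2}$. So the mean of $[e]$ is at most $Cl^{-1/2}$. By L\'evy's concentration inequality \cite{MS}, $[e]$ exceeds its mean by more than $l^{-1/2}$ only on a set of normalized measure at most $2e^{-c_0/b^2}$, where $c_0>0$ is absolute.

The unit sphere of an $M$-dimensional subspace of $H_0$ has a $\frac12$-net of at most $5^M$ points. If $2\cdot5^M<e^{c_0/b^2}$, some rotation of $H_0$ moves the whole net off the exceptional set. On the unit sphere of the rotated subspace, $[e]$ is at most twice its maximum over the rotated net. For large $N$ we may take $M\geq cN^{2/p}$, and Step 1 follows.

{\it Step 2. The functions $v=(e\cdot x)f$, with $e\in H$, have the required property.}

Let $e\in H$ be a unit vector. Put $g(x)=e\cdot x$, $v=gf$, $A=\|\nabla v\|_p$ and $B=\|v\|_p$, so that $A\geq B$. Integration by parts and H\"older's inequality give
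$$1=\int_Df^pdx=-p\int_Dv\,f^{p-2}\,e\cdot\nabla f\,dx\leq pB[e].$$
Hence $B\geq c\sqrt N$, and $B\geq1$ for large $N$.

Put $\xi=g\nabla f$ and $\eta=fe$. Then $\nabla v=\xi+\eta$ and $\|\eta\|_p=1$. Testing the equation for $f$ with $|g|^pf$ gives
$$\int_D\big(|\xi|^p+p|\xi|^{p-2}\xi\cdot\eta\big)dx=B^p.$$
By Taylor's formula and H\"older's inequality,
$$A^p-B^p\leq\frac{p(p-1)}2\int_D(|\xi+\eta|+|\eta|)^{p-2}|\eta|^2dx\leq\frac{p(p-1)}2(A+1)^{p-2}.$$
Thus $1-(B/A)^p\leq C/A^2\leq C/N$, which is the desired inequality for large $N$.
\end{proof}

Apply Lemma \ref{l7} to each $D_j$ and take the direct sum of the resulting subspaces. By \eq{12} and (I1),
$$cN^{2/p}\,\nu\leq\NN\big((1+C/N)(\lambda_k+\|V\|_\infty)+\|V\|_\infty+1\big).$$
By Theorem \ref{t1}, the right-hand side is asymptotic to $(1+C/N)^{N/p}k\leq e^{C/p}k$ as $k\to\infty$. This proves c). The proof of Theorem \ref{t3} is complete. \hfill$\Box$
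\smallskip

\noindent{\bf Remark 2.} In b) and c) all lower bounds for the index come from odd images of spheres. On Lipschitz domains these two assertions therefore hold for the cogenus eigenvalues of \cite{DR} as well. One only has to replace Theorem \ref{t1} by the Weyl law of \cite{B}.

\section{Proof of Theorem \ref{t4}}
Let $\lambda_k(p)$ be the eigenvalues of $-\Delta_p$ in the unit cube, for $i=i_c$. Each of them is continuous in $p$ by \cite{DM}. By \eq{11}, $k\lambda_k(p)^{-N/p}\to w_p$ locally uniformly in $p$. Hence $w_p$ is continuous.

Extend $p(x)$ to a H\"older continuous function on $\RR^N$ with the same bounds. Take a grid of cubes $Q_j$ of side $\delta=\lambda^{-1/2}$. Let $\alpha_j$ and $\beta_j$ be the infimum and supremum of $p$ on $Q_j$, and let $\alpha(x)$ and $\beta(x)$ be the corresponding step functions. Then $\beta-\alpha\leq\epsilon$, where $\epsilon=\epsilon(\lambda)$ satisfies $\lambda^\epsilon\to1$ as $\lambda\to\infty$. All the terms $o(1)$ below are uniform in $u$.

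Let $\alpha\leq h_1\leq h_2\leq\beta$ be two measurable exponents. Separating the cases $t<1/\lambda$ and $t\geq1/\lambda$, we get
\begin{equation}\label{13}
t^{h_1(x)}\leq\lambda^\epsilon t^{h_2(x)}+\lambda^{-1}\qquad\mbox{for all }t\geq0.
\end{equation}
In the opposite direction, if $u\in W_0^{1,p(x)}(\Omega)$ and $|\nabla u|_{p(x)}\leq\lambda$, then
\begin{equation}\label{14}
\int_\Omega|u|^{h_2(x)}dx\leq(1+o(1))\int_\Omega|u|^{h_1(x)}dx+o(1).
\end{equation}
To see this, note that for some fixed $\kappa>0$ the Sobolev embedding \cite{KR} gives $\int_\Omega|u|^{p(x)+2\kappa}dx\leq C\lambda^{p^++2\kappa}$. Fix $R$ with $R\kappa>p^++2\kappa$, and take $\lambda$ so large that $\epsilon\leq\kappa$. The integral of $|u|^{h_2}$ over $\{|u|>\lambda^R\}$ is at most $C\lambda^{p^++2\kappa-R\kappa}=o(1)$. Elsewhere $|u|^{h_2}\leq\lambda^{R\epsilon}|u|^{h_1}$. This proves \eq{14}.

Fix $\eta\in(0,1)$. We begin with the upper bound. Suppose that $|u|_{p(x)}=1$ and $|\nabla u|_{p(x)}<\lambda$. By \eq{13} and \eq{14},
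$$\int_\Omega|\nabla u/\lambda|^{\alpha(x)}dx\leq1+o(1),\qquad\int_\Omega|u|^{\alpha(x)}dx\geq1-o(1).$$
Hence, for large $\lambda$, there is a cube $Q_j$ meeting $\Omega$ on which
$$\int_{Q_j}|\nabla u|^{\alpha_j}dx<((1+\eta)\lambda)^{\alpha_j}\int_{Q_j}|u|^{\alpha_j}dx.$$
This condition is unchanged when $u$ is multiplied by a nonzero constant. By (I1), (I2), \eq{11} and the continuity of $w_p$,
$${\mathcal M}(\lambda)\leq\sum_{Q_j\cap\Omega\neq\emptyset}n_{\alpha_j}\big((1+\eta)\lambda\delta\big)=(1+\eta)^N\lambda^N\Big(\int_\Omega w_{p(x)}\,dx+o(1)\Big).$$

For the lower bound we use the cubes $Q_j\subset\Omega$. Let $u=\sum_ju_j\neq0$, where each $u_j\in W_0^{1,\beta_j}(Q_j)$ is either zero or satisfies
$$\int_{Q_j}|\nabla u_j|^{\beta_j}dx<((1-\eta)\lambda)^{\beta_j}\int_{Q_j}|u_j|^{\beta_j}dx.$$
Multiply $u$ by a constant so that $\int_\Omega|u|^{\beta(x)}dx=1$. By \eq{13}, for large $\lambda$,
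$$\int_\Omega|\nabla u/\lambda|^{p(x)}dx\leq\lambda^\epsilon(1-\eta)+|\Omega|/\lambda\leq1-\eta/2.$$
So $|\nabla u|_{p(x)}\leq(1-\eta/2)^{1/p^+}\lambda$. Then \eq{14} gives $|u|_{p(x)}\geq1-o(1)$, and hence $|\nabla u|_{p(x)}<\lambda|u|_{p(x)}$ for large $\lambda$. By Lemma \ref{l6} and \eq{11},
$${\mathcal M}(\lambda)\geq\sum_{Q_j\subset\Omega}d_{\beta_j}\big((1-\eta)\lambda\delta\big)=(1-\eta)^N\lambda^N\Big(\int_\Omega w_{p(x)}\,dx+o(1)\Big).$$
We let $\eta\to0$. The proof of Theorem \ref{t4} is complete. \hfill$\Box$

\end{document}
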